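# Conformal classes without constant Q-curvature on every manifold of dimension at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension $n\ge5$, every metric is a $C^{1,\alpha}$ limit of metrics that are not conformal to any metric of constant $Q$-curvature. The scalar curvatures converge uniformly, and the nonexistence is stable under $C^2$-small perturbations. Thus the Yamabe problem for $Q$-curvature has a negative answer even for positive scalar curvature metrics on the sphere. We prove the analogous result for the GJMS operators of every order $2k$ with $4\le 2k<n$. We also give counterexamples in dimensions three and four, and show that in dimension four every class of positive Yamabe invariant does contain a metric of constant $Q$-curvature.

## 1. Introduction

Manifolds are closed and connected, metrics are smooth, and $\Delta=\operatorname{div}\nabla$. For $n\ge3$ put $J=R/(2(n-1))$ and $A=(\mathrm{Ric}-Jg)/(n-2)$. The $Q$-curvature and the Paneitz operator are
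$$Q=-\Delta J-2|A|^2+\tfrac n2J^2,\qquad Pu=\Delta^2u+\operatorname{div}\big((4A-(n-2)Jg)\nabla u\big)+\tfrac{n-4}2Qu .$$
This is the case $k=2$ of the GJMS operators [GJMS, GZ], which are formally self-adjoint with principal part $(-\Delta)^k$. For $n\ne2k$, the $Q$-curvature of order $2k$ of $\tilde g=u^{4/(n-2k)}g$ is given by
$$P_gu=\tfrac{n-2k}{2}\,Q_{\tilde g}\,u^{q},\qquad q=\tfrac{n+2k}{n-2k}.\tag{1.1}$$
For $n=4$ and $k=2$ one has instead $P_gw+Q_g=Q_{e^{2w}g}e^{4w}$.

The basic question of the subject is the analogue of the Yamabe problem [HY3, Problem 3.3]: *does every conformal class contain a metric of constant $Q$-curvature?*

### Previous results

Let $Y$ denote the Yamabe invariant, and first let $k=2$ and $n\ge5$.

- Gursky and Malchiodi [GM] proved existence when $R\ge0$ and $0\not\equiv Q\ge0$. Hang and Yang [HY1, HY2] replaced $R\geq 0$ by $Y>0$, using their theorem on the sign of the Green's function.
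- Gursky, Hang and Lin [GHL] for $n\ge6$, and Li [Li] for $n=5$, proved existence when $Y>0$ and $P>0$.
- Hang [H] proved that every class with $Y>0$ contains a metric with $Q>0$, $Q\equiv0$ or $Q<0$. For $Y>0$, this left only the negative case open.
- Hang also reports examples with $n\geq5$ and $Y<0$ in which this trichotomy fails (reference [Z] of [H], which I know only through his description). These classes have no metric of constant $Q$-curvature. By Hang's theorem, that obstruction cannot occur when $Y>0$.

For $3\le k<n/2$, existence is known under positivity hypotheses on $P$ and its Green's function [MV, MN]. For $n=4$, it is known when $\ker P=\mathbb R$ and $\int Q$ is not a positive multiple of $16\pi^2$ [CY, DM], and when $Y>0$ and $\int Q\ge0$ [G, CY].

To my knowledge, no counterexample was known with $Y>0$, with $k\ge3$, or with $n\in\{3,4\}$.

### New results

**Theorem A.** *Let $(M,g)$ be any closed Riemannian manifold of dimension $n\ge5$, and let $K\ge1$. There are metrics $g_j$, and $C^2$-neighbourhoods $\mathcal U_j$ of $g_j$, with the following properties.*

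1. *The $g_j$ are bounded in $C^2$, $g_j\to g$ in $C^{1,\alpha}$ for every $\alpha<1$, and $R_{g_j}\to R_g$ uniformly.*
2. *For every $g'\in\mathcal U_j$, the class $[g']$ contains a metric with $Q<0$. It contains no metric with $Q\ge0$ everywhere, and none with $-K\le Q\le-1$ everywhere. In particular, it contains no metric of constant $Q$-curvature.*

So every manifold of dimension $n\geq5$ that admits positive scalar curvature carries an open set of counterexamples with $Y>0$. The hypothesis on $Q$ in the theorems of Gursky–Malchiodi and Hang–Yang therefore cannot be removed on any such manifold. The convergence in (1) cannot in general be improved to $C^2$ (Remark 5.1).

**Theorem B.** *Let $3\le k<n/2$ and $K\geq 1$, and let $(M^n,g)$ be any closed Riemannian manifold. There are metrics $g_j$, bounded in $C^k$ and converging to $g$ in $C^{k-1,\alpha}$ for every $\alpha<1$, and $C^{2k}$-neighbourhoods $\mathcal U_j$ of $g_j$, such that conclusion (2) of Theorem A holds for the $Q$-curvature of order $2k$.*

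In particular, for $k\ge3$ there are counterexamples on $S^n$ whose sectional curvatures are arbitrarily close to $1$.

**Theorem C.** *Let $k=2$.*

1. *In each of the dimensions $3$ and $4$ there is a closed manifold with a conformal class in which the $Q$-curvature of every metric changes sign.*
2. *In dimension $4$, every conformal class with $Y>0$ contains a metric of constant $Q$-curvature.*

Thus the problem has a negative answer in every dimension $n\ge3$. Restricted to $Y>0$, the answer is positive for $n=4$ and negative for $n\ge5$. The case $n=3$, $Y>0$ is not settled here.

### Method

We first construct a potential $V>0$ for which $(P_g-V)u+u^q=0$ has no positive solution. Up to a constant, $V$ is a thin wall of height $\Lambda$ around a hypersurface. A test function shows that any solution has $\max u^{q-1}>\Lambda/2$, and a blow-up argument shows that the wall is too thin for this. We then realize $P_g-V$ as a norm limit of the operators of rapidly oscillating metrics.

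The hypersurface consists of many small spheres, at the critical density of Cioranescu and Murat [CM]. The use of oscillations to produce a curvature term in the limit is borrowed from the theory of high-frequency gravitational waves [B].

## 2. A potential with no positive solutions

Call a differential operator $L$ on $(M,g)$ *admissible* if it has smooth real coefficients, is formally self-adjoint, and $L-(-\Delta)^k$ has order at most $2k-1$. In this section $2\le k<n/2$.

**Proposition 2.1.** *Let $L$ be admissible and $K\ge1$. There is a smooth $V>0$ such that:*

(a) *$(L-V)1<0$;*

(b) *if $0\le u\in H^k(M)$ solves $(L-V)u+thu^q=0$, where $t\ge0$ is a constant and $h$ is measurable with $1\le h\le K$, then $u=0$.*

Below, $\chi$ is a smooth radial cutoff on $\mathbb R^n$ or $\mathbb R$. It satisfies $0\le\chi\le1$, equals $1$ on $B_{1/2}$, and has compact support in $B_1$.

### A barrier

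The next lemma is false for $k=1$, by the Hopf boundary lemma.

**Lemma 2.2.** *Let $L$ be admissible. There are a finite union $\Sigma$ of disjoint small geodesic spheres and a function $\eta\in C^2(M)$, smooth off $\Sigma$ and up to $\Sigma$ from each side, such that for some $c>0$*
$$\eta|_\Sigma=0,\qquad \eta\ge c\operatorname{dist}(\cdot,\Sigma)^2,\qquad L\eta\ge1\ \text{ on }M\setminus\Sigma .$$

*Proof.* **Step 1: a Euclidean profile.** Put $m=n-2k$ and $\epsilon=1/(2k)$. Define
$$\Psi(y)=\begin{cases}a_1\big[(1-|y|^2)^2+(1-|y|^2)^k\big],&|y|\le1,\\[2pt] a_2\displaystyle\int_1^{|y|}\sigma^{-m-1}\big(1+\sigma^{-\epsilon}-2\sigma^{-2}\big)\,d\sigma,&|y|\ge1.\end{cases}$$
Choose $a_2>0$ so that $\Psi(\infty)=1$. Both pieces vanish with their gradients on $|y|=1$, and both have positive second radial derivative there. Choose $a_1>0$ so that $\Psi\in C^2$. Then $\Psi>0$ off the unit sphere, and for $|y|\ge1$,
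$$\Psi=1-\tfrac{a_2}{m}|y|^{-m}-\tfrac{a_2}{m+\epsilon}|y|^{-m-\epsilon}+\tfrac{2a_2}{m+2}|y|^{-m-2}.\tag{2.1}$$

Let $\Delta_0$ be the Euclidean Laplacian. We have
$$(-\Delta_0)^k|y|^{-\gamma}=|y|^{-\gamma-2k}\prod_{i=0}^{k-1}(\gamma+2i)(n-2-\gamma-2i).$$
The product vanishes for $\gamma=m$ and, because $k\ge2$, for $\gamma=m+2$. For $\gamma=m+\epsilon$ one factor is negative and the others are positive. Inside the unit ball, $(-\Delta_0)^k\Psi$ is a positive constant. Hence, for $|y|\neq1$,
$$(-\Delta_0)^k\Psi\ge c(1+|y|)^{-n-\epsilon},\qquad|\partial^l(\Psi-1)|\le C_l(1+|y|)^{-m-l}.\tag{2.2}$$

**Step 2: many copies.** Let $N$ be a large constant, to be fixed in Step 3. For small $\rho$, take a maximal family of disjoint balls $B_\rho(x_i)$, and define $\delta$ by $\delta^m=N\rho^n$. Then $\delta/\rho\to0$ as $\rho\to0$. Put $\Sigma=\bigcup_i\partial B_\delta(x_i)$.

In normal coordinates $x$ on each $B_\rho(x_i)$, set
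$$U=1+\chi(x/\rho)\big(\Psi(x/\delta)-1\big),\quad s=1+\frac{|x|}\delta,\quad G=\delta^{-2k}s^{-n-\epsilon},\quad E=\delta^{1-2k}s^{1-n}.$$
Outside these balls set $U=1$ and $G=E=0$. All estimates below are uniform on $M\setminus\Sigma$ as $\rho\to0$ with $N$ fixed.

Since $\delta s\le2\rho$, (2.2) gives $|\partial^l(U-1)|\le C\delta^{-l}s^{-m-l}$ in each ball. Therefore
$$\sum_{l<2k}|\partial^l(U-1)|+|x|\,|\partial^{2k}U|\le CE,\qquad LU=L1+(-\Delta_0)^kU+O(E).\tag{2.3}$$
With $\vartheta=1-\frac{2k+1}{n+\epsilon}>0$, we also have
$$E=\delta^{\vartheta}G^{\frac{n-1}{n+\epsilon}}\le\delta^\vartheta(1+G).\tag{2.4}$$

For $y\ne0$ let $F(y)=-\frac{a_2}m(-\Delta_0)^k(\chi|y|^{-m})$, and set $F(0)=0$. This function is smooth and supported in $\frac12\le|y|<1$. Moreover $\int F>0$, because $|y|^{-m}$ is a positive multiple of the fundamental solution of $(-\Delta_0)^k$ and the distribution $(-\Delta_0)^k(\chi|y|^{-m})$ has total integral zero.

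On $|x|\le\rho/2$ we have $(-\Delta_0)^kU\ge cG$. On $\rho/2\le|x|\le\rho$ we have $G\le CN(\delta/\rho)^\epsilon=o(1)$, and (2.1) gives $(-\Delta_0)^kU=NF(x/\rho)+o(1)$. With a smaller $c>0$, (2.3) and (2.4) now give
$$LU\ge f_\rho+cG-o(1),\qquad f_\rho:=L1+N\sum_iF\big(\exp_{x_i}^{-1}(\cdot)/\rho\big).\tag{2.5}$$
The functions $f_\rho$ are smooth and bounded uniformly in $\rho$.

**Step 3: averaging.** The balls $B_{3\rho}(x_i)$ cover $M$. So for continuous $\varphi\ge0$,
$$\int(f_\rho-L1)\varphi=N\Big(\int F\Big)\rho^n\sum_i\varphi(x_i)+o(1)\ge c_0N\int\varphi-o(1),$$
where $c_0>0$ is independent of $N$. Fix $N$ with $c_0N+\min L1\ge2$. Along a sequence $\rho\to0$, the $f_\rho$ converge weak-$*$ in $L^\infty$ to some $f\ge2$.

Put $\tilde f_\rho=e^{\rho\Delta}f\ge2$ and $\theta=(1-\Delta)^{-k}(\tilde f_\rho-f_\rho)$. The smooth functions $\theta$ tend to zero weakly in $W^{2k,p}$ for every $1<p<\infty$, and hence strongly in $C^{2k-1}$. Consequently $L\theta=\tilde f_\rho-f_\rho+o(1)$, which is bounded.

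Let $\eta=(1+\theta)U$. The Leibniz rule and (2.3)–(2.5) give
$$L\eta=(1+\theta)LU+L\theta+O(E)+o(1)\ge\tilde f_\rho+(c-o(1))G-o(1).$$
This is at least $1$ for small $\rho$. Fix such a $\rho$, with $|\theta|<1$. The other properties of $\eta$ follow from those of $\Psi$. ∎

### The wall

**Lemma 2.3.** *Let $L$ be admissible with $L1<0$, and let $\Sigma$ be as above. For small $\tau>0$ put $\Lambda=\tau^{\frac12-2k}$. There are smooth functions $\eta_\tau$ and $V_\tau$ such that $0\le V_\tau\le\Lambda$, $V_\tau$ is supported within distance $C\tau$ of $\Sigma$, and*
$$(L-V_\tau+W)\eta_\tau>0\quad\text{for every function }W\text{ with }0\le W\le\Lambda/2 .$$

*Proof.* Use coordinates $(y,z)$ near $\Sigma$, where $y\in\Sigma$ and $z$ is the signed distance. Write $\eta=a(y)z^2+r$, with $a$ smooth and $r=O(|z|^3)$. By one-sided smoothness, $|\nabla^lr|\le C\tau^{3-l}$ on $0<|z|\le\tau$ for $l\le2k$. The function
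$$\eta_\tau=\eta-\chi(z/\tau)\,r-B\tau^2$$
is smooth on $M$. Fix $B$, independent of $\tau$, so that $\eta_\tau\le-\tau^2$ on the collar $|z|\le\tau$. On the collar, $|L\eta_\tau|\le C\tau^{3-2k}$. Off the collar, $L\eta_\tau=L\eta-B\tau^2L1\ge1$.

Choose a smooth $V_\tau$ with values in $[0,\Lambda]$, equal to $\Lambda$ where $\eta_\tau\le0$ and to $0$ where $\eta_\tau\ge\tau^{2k}$. The claim on its support follows from $\eta\ge c\operatorname{dist}(\cdot,\Sigma)^2$. For $0\le W\le\Lambda/2$,
$$(L-V_\tau+W)\eta_\tau\ge L\eta_\tau+\tfrac\Lambda2\max(-\eta_\tau,0)-\tau^{1/2}.$$
Off the collar this is at least $1-\tau^{1/2}$. On the collar it is at least $\frac12\tau^{\frac52-2k}-C\tau^{3-2k}-\tau^{1/2}$. Both bounds are positive for small $\tau$. ∎

**Lemma 2.4.** *Let $U\ge0$ be a bounded weak solution of $(-\Delta_0)^kU+hU^q=0$ on $\mathbb R^n$, where $0<c\le h\le C$. Then $U=0$.*

*Proof.* By interior estimates, $U$ is uniformly locally in $H^{2k}$. Let $\omega=\exp(-\sqrt{1+|y|^2/R^2})$, so that $\omega U\in H^{2k}(\mathbb R^n)$. We have
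$$\omega(-\Delta_0)^k\omega^{-1}=(-\Delta_0)^k+\sum_{|\alpha|<2k}R^{|\alpha|-2k}c_\alpha(y/R)\partial^\alpha,$$
where the $c_\alpha$ and their derivatives are bounded. Gårding's inequality, rescaled and applied to $\omega U$, gives
$$\int\omega^2U^{q+1}\le CR^{-2k}\int\omega^2U^2 .$$
Since $\frac2{q+1}=1-\frac{2k}n$ and $\int\omega^2=CR^n$, Hölder's inequality yields, for every $T\ge0$,
$$\int\omega^2U^{q+1}\le CR^{-2k}T^n+C\Big(\int_{|y|>T}\omega^2U^{q+1}\Big)^{1-2k/n}.$$
Taking $T=0$ and $R\to\infty$ shows that $U\in L^{q+1}$. Letting $R\to\infty$ and then $T\to\infty$ gives $U=0$. ∎

### Proof of Proposition 2.1

Subtract a positive constant from $L$ so that $L1<0$. This constant is added to $V$ at the end, which gives $V>0$ and (a). It remains to prove (b) for $V_\tau$ when $\tau$ is small.

Suppose that, along a sequence $\tau\to0$, there are nonzero solutions $u\ge0$ of
$$(L-V_\tau)u+thu^q=0,$$
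where $u,t,h$ depend on $\tau$.

Each $u$ is bounded. Indeed, $D=(1-\Delta)^k-L+V_\tau$ has order at most $2k-1$, and $(1-\Delta)^{-k}$ preserves positivity, so
$$0\le u\le(1-\Delta)^{-k}Du.$$
The operator on the right maps $L^p$ to $W^{1,p}$ for $1<p<\infty$. Finitely many applications of the Sobolev inequality give $u\in L^\infty$. Hence $u\in W^{2k,p}$ for all $p<\infty$.

Put $W=thu^{q-1}$. Then $\int u\,(L-V_\tau+W)\eta_\tau=0$, so Lemma 2.3 forces $\|W\|_\infty>\Lambda/2$. Define $r$ by $r^{-2k}=\|W\|_\infty$. Then $r^{2k}\Lambda\le2$ and $r\to0$.

At a maximum point $x_\tau$ of $u$, set
$$U_\tau(y)=\frac{u(\exp_{x_\tau}(ry))}{u(x_\tau)},\qquad \hat V_\tau(y)=r^{2k}V_\tau(\exp_{x_\tau}(ry)).$$
Then $0\le U_\tau\le1=U_\tau(0)$ and
$$L_\tau U_\tau-\hat V_\tau U_\tau+\hat h_\tau U_\tau^q=0 .$$
Here the coefficients of $L_\tau$ converge locally smoothly to those of $(-\Delta_0)^k$, and $K^{-1}\le\hat h_\tau\le K$, $0\le\hat V_\tau\le2$.

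The support of $V_\tau$ meets a ball of radius $Rr$ in volume at most $C\tau(Rr)^{n-1}$. Therefore
$$\int_{B_R}\hat V_\tau\le C_R\,\Lambda\tau r^{2k-1}\le C_R\,\tau\Lambda^{1/(2k)}=C_R\,\tau^{1/(4k)}\longrightarrow0 .$$
By interior $W^{2k,p}$ estimates, a subsequence of $U_\tau$ converges locally uniformly. We may also assume that $\hat h_\tau$ converges weak-$*$. The limit $U$ satisfies the hypotheses of Lemma 2.4 and $U(0)=1$, a contradiction. ∎

## 3. Stability

From now on, either $k=2$ and $n\ge3$, or $3\le k<n/2$. Fix a background metric $g$ and an exponent $p>n$. For another metric $g'$ put
$$\hat P_{g'}=\frac{d\mu_{g'}}{d\mu_g}P_{g'} .$$
This operator is formally self-adjoint with respect to $d\mu_g$. Convergence *in norm* means convergence in operator norm both as maps $H^k\to H^{-k}$ and as maps $W^{k,p}\to W^{-k,p}$.

**Lemma 3.1.** *Suppose that $\hat P_{g_j}\to L$ in norm, with $L$ admissible. If $\zeta$ is smooth and $L\zeta>0$, then for large $j$ there are smooth $\zeta_j$ with $P_{g_j}\zeta_j>0$ and $\zeta_j\to\zeta$ uniformly.*

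*Proof.* For a large constant $\beta$, the map $L+\beta:W^{k,p}\to W^{-k,p}$ is invertible. So $\zeta_j=(\hat P_{g_j}+\beta)^{-1}(L+\beta)\zeta$ is defined for large $j$, and tends to $\zeta$ in $W^{k,p}\subset C^0$. It is smooth by elliptic regularity. Finally, $\hat P_{g_j}\zeta_j=L\zeta+\beta(\zeta-\zeta_j)\to L\zeta$ uniformly. ∎

**Lemma 3.2.** *Let $n>2k$, and let $V$ be given by Proposition 2.1 for $L=P_g$ and the constant $4K$. Suppose that $g_j\to g$ uniformly and $\hat P_{g_j}\to P_g-V$ in norm. Then, for large $j$, the class $[g_j]$ has the properties listed in Theorem A(2).*

*Proof.* Lemma 3.1 with $\zeta=-1$ gives $w_j>0$ with $P_{g_j}w_j<0$. By (1.1), $[g_j]$ contains a metric with $Q<0$. For every smooth $u>0$,
$$\int w_jP_{g_j}u\,d\mu_{g_j}=\int uP_{g_j}w_j\,d\mu_{g_j}<0.$$
So $[g_j]$ contains no metric with $Q\ge0$.

Suppose that infinitely many $[g_j]$ contain a metric with $-K\le Q\le-1$. Normalize its conformal factor $u_j>0$ by $\|u_j\|_{L^2}=1$. For large $j$ we have $\frac12\le d\mu_{g_j}/d\mu_g\le2$, so
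$$\hat P_{g_j}u_j+t_jh_ju_j^q=0,\qquad t_j>0,\quad1\le h_j\le4K .$$
Test this with $u_j$. Norm convergence and Gårding's inequality for $P_g-V$ give
$$c\|u_j\|_{H^k}^2+t_j\int u_j^{q+1}\le C .$$
Thus $u_j$ is bounded in $H^k$, and $t_j$ is bounded by Hölder's inequality.

Along a subsequence, $u_j\to u$ weakly in $H^k$ and strongly in $L^2$ and $L^q$, because $q<2n/(n-2k)$. We may also assume that $t_j\to t$ and that $h_j\to h$ weak-$*$. Then $u\ge0$, $\|u\|_{L^2}=1$ and $(P_g-V)u+thu^q=0$. This contradicts Proposition 2.1. ∎

## 4. Realizing a potential by oscillating metrics

Choose finitely many smooth functions $\chi_a$, supported in small coordinate balls, with $\sum\chi_a^2=1$. On each ball choose a function $f_a$ without critical points, and orthonormal 1-forms $e_a,e_a'$ orthogonal to $df_a$. Multiply the $f_a$ by constants so that the ranges of $|df_a|$ on $\operatorname{supp}\chi_a$ are pairwise disjoint. Then $d(f_a\pm f_{a'})\ne0$ on $\operatorname{supp}\chi_a\cap\operatorname{supp}\chi_{a'}$ for $a\ne a'$. Put
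$$T_a=\frac{\chi_a}{\sqrt2\,|df_a|^k}\,(e_a\otimes e_a-e_a'\otimes e_a'),\qquad H_j=j^{-k}\sum_a\cos(jf_a)\,T_a .$$
Then
$$\operatorname{tr}T_a=0,\qquad T_a(\nabla f_a,\cdot)=0,\qquad\sum_a|df_a|^{2k}|T_a|^2=1,\qquad|\nabla^lH_j|\le C_lj^{l-k}.\tag{4.1}$$

**Proposition 4.1.** *There is a constant $c_{n,k}>0$ such that, for every $b\in C^\infty(M)$, the metrics $g_j=g+bH_j$ satisfy*
$$\hat P_{g_j}\to P_g-\tfrac{n-2k}2\,c_{n,k}\,b^2\quad\text{in norm}.$$
*For $k=2$ we have $c_{n,2}=\frac1{4(n-2)^2}$, $R_{g_j}\to R_g$ uniformly, and*
$$\int Q_{g_j}\phi_j\,d\mu_{g_j}\to\int(Q_g-c_{n,2}b^2)\phi\,d\mu_g\quad\text{whenever }\phi_j\rightharpoonup\phi\text{ in }H^2.\tag{4.2}$$
*For $k=2$ all these conclusions persist if $g_j$ is changed by $o(1)$ in $C^2$.*

### Proof for $k=2$

The principal part of the linearized Ricci tensor in the direction $H$ is
$$\tfrac12\big(-\Delta H_{il}-\nabla_i\nabla_l\operatorname{tr}H+\nabla_i(\operatorname{div}H)_l+\nabla_l(\operatorname{div}H)_i\big).$$
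The remaining terms of $\mathrm{Ric}_{g+H}-\mathrm{Ric}_g$ are $O(|H|+|\nabla H|^2+|H||\nabla^2H|)$. So (4.1) gives, uniformly,
$$\mathrm{Ric}_{g_j}=\mathrm{Ric}_g+\frac b2\sum_a|df_a|^2\cos(jf_a)T_a+o(1).$$
This formula is unaffected by an $o(1)$ change of $g_j$ in $C^2$.

The oscillating term is trace-free, so $J_{g_j}\to J_g$ uniformly. By nonstationary phase, we have the weak-$*$ limits in $L^\infty$
$$A_{g_j}\rightharpoonup A_g,\qquad 2|A_{g_j}|^2\rightharpoonup2|A_g|^2+\frac{b^2}{4(n-2)^2}.\tag{4.3}$$

For any metric,
$$\int Q\phi\,d\mu=\int\Big(-J\Delta\phi+\big(\tfrac n2J^2-2|A|^2\big)\phi\Big)d\mu,\tag{4.4}$$
$$\int vPu\,d\mu=\int\Big(\Delta u\Delta v-4A(\nabla u,\nabla v)+(n-2)J\langle\nabla u,\nabla v\rangle\Big)d\mu+\frac{n-4}2\int Q\,uv\,d\mu .\tag{4.5}$$
Formulas (4.3) and (4.4) give (4.2).

Now substitute (4.4), with $\phi=uv$, into (4.5). Since $g_j\to g$ in $C^1$, all coefficients converge uniformly except those in the terms $A(\nabla u,\nabla v)$ and $|A|^2uv$. Let $u$ and $v$ range over the unit balls of $W^{2,r}$ and $W^{2,r'}$, where $r\in\{2,p\}$ and $r'$ is the conjugate exponent. By Rellich's theorem, $du\otimes dv$ and $uv$ range over relatively compact subsets of $L^1$. The convergence (4.3) is uniform on such sets. This proves convergence in norm. ∎

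### Proof for $k\ge3$

This part is needed only for Theorem B. Put $\gamma=\frac n2-k$.

**Step 1: a plane wave.** Let $g_0$ be a Euclidean metric on $\mathbb R^n$. Let $\xi\neq0$ and $T$ be constant, with $\operatorname{tr}T=0$ and $T\xi=0$, and put $g_\varepsilon=g_0+\varepsilon\cos(\xi\cdot x)T$. We claim that
$$P_{g_\varepsilon}1=\varepsilon^2\Theta+O(\varepsilon^3),\quad\text{where }\Theta\text{ has mean }-\gamma\,c_{n,k}|\xi|^{2k}|T|^2\text{ and }c_{n,k}>0.\tag{4.6}$$
By scaling, we may take $|\xi|=1$.

We use the construction of $P$ from the Poincaré metric [FG, GZ]. Write $[\,\cdot\,]_l$ for the coefficient of $r^l$, and a prime for $\partial_r$. Given a boundary metric, the equation $\mathrm{Ric}(g_+)=-ng_+$ for $g_+=r^{-2}(dr^2+g(r))$ determines the even formal series $g(r)$ uniquely through order $r^{2k}$, since $2k<n$. Put $\lambda=\frac12\log(\det g(r)/\det g(0))$ and
$$\mathcal DF:=r^{-\gamma}\big(\Delta_{g_+}+\gamma(n-\gamma)\big)(r^\gamma F)=r^2F''+(1-2k)rF'+r\lambda'(rF'+\gamma F)+r^2\Delta_{g(r)}F .$$
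For each $F_0$ there is a unique $F=\sum_{i<k}F_ir^{2i}$ with $\mathcal DF=O(r^{2k})$, and
$$PF_0=(-1)^kC_k[\mathcal DF]_{2k},\qquad C_k=4^{k-1}((k-1)!)^2 .$$

The tangential Einstein equation, linearized at the flat metric, is
$$r\dot g''+(1-n)\dot g'-(\operatorname{tr}\dot g')g_0-2r\,\dot{\mathrm{Ric}}=0.$$
For the boundary metric $g_\varepsilon$ it gives, through order $r^{2k}$,
$$g(r)=g_0+\varepsilon\varphi(r)\cos(\xi\cdot x)T+O(\varepsilon^2),$$
where $\varphi=\sum_{i\le k}\varphi_ir^{2i}$, $\varphi_0=1$ and $2i(2i-n)\varphi_i=\varphi_{i-1}$. Thus $(-1)^i\varphi_i>0$, and so
$$S:=(-1)^k[(\varphi')^2]_{2k-2}=\sum_{i=1}^{k-1}4i(k-i)|\varphi_i\varphi_{k-i}|>0 .$$

Since $T$ is trace-free, $\lambda=O(\varepsilon^2)$. The $rr$ component of the Einstein equation is $\lambda''-\lambda'/r=-\frac14|g'|^2$, valid through order $r^{2k-2}$. It gives
$$2k(2k-2)[\lambda]_{2k}=-\tfrac14(-1)^kS\,\varepsilon^2|T|^2\cos^2(\xi\cdot x)+O(\varepsilon^3).$$
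Take $F_0=1$. Then $F_i=O(\varepsilon^2)$ for $i\ge1$, so
$$[\mathcal DF]_{2k}=2k\gamma[\lambda]_{2k}+\Delta_0F_{k-1}+O(\varepsilon^3).$$
The term $\Delta_0F_{k-1}$ has mean zero by periodicity. This proves (4.6) with $c_{n,k}=C_kS/(16(k-1))$. For $k=2$, this formula gives the constant found above.

**Step 2: a uniform bound.** In coordinates, the coefficient of $\partial^\alpha$ in $P$ is a universal polynomial in the metric, its inverse and its derivatives. Each monomial contains $2k-|\alpha|$ derivatives in total. Hence
$$\hat P_{g_j}-P_g=\sum_{|\alpha|\le2k}(\ell_\alpha+E_\alpha)\partial^\alpha,$$
where $\ell_\alpha$ is linear in $bH_j$ and $E_\alpha$ is at least quadratic. By (4.1), $|\partial^lE_\alpha|\le Cj^{l-|\alpha|}$. Also, $\ell_\alpha$ is a finite sum of terms
$$j^{l-k}\,\psi(x)\,e^{\pm\sqrt{-1}\,jf_a},\qquad l\le2k-|\alpha|,\tag{4.7}$$
with $\psi$ smooth, independent of $j$, and supported in $\operatorname{supp}\chi_a$.

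Let $D_j=\hat P_{g_j}-P_g+\gamma c_{n,k}b^2$. For $1<r<\infty$ we claim that
$$|\langle D_ju,v\rangle|\le C\big(j^{-1}\|u\|_{k,r}\|v\|_{k,r'}+\|u\|_{k,r}\|v\|_{k-1,r'}+\|u\|_{k-1,r}\|v\|_{k,r'}\big),\tag{4.8}$$
where $\|\cdot\|_{l,r}$ is the $W^{l,r}$ norm. We work in charts, using a partition of unity.

If $|\alpha|\ge k$, integrate by parts until $k$ derivatives remain on $u$. A resulting term with $i\le k$ derivatives on $v$ has coefficient $O(j^{-i})$, so it satisfies (4.8).

If $|\alpha|<k$, then $E_\alpha$ is bounded. In the terms (4.7), integrate by parts $k-|\alpha|$ times against the phase. The coefficients become bounded, and at most $k$ derivatives fall on $u$ and $v$ together. This proves (4.8).

**Step 3: convergence on a fixed function.** Let $u$ be smooth. We show that $D_ju\to0$ in $W^{-k,r}$.

A term (4.7) has $W^{-k,r}$ norm $O(j^{l-2k})$, so only $\alpha=0$, $l=2k$ matters. In these terms all derivatives fall on the cosine. At each point, their sum for a given $a$ is the first-order term of (4.6) with $(g_0,\xi,T)=(g,df_a,bT_a)$ frozen at that point. That term is zero.

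For $\alpha\ne0$, $E_\alpha\to0$ uniformly. Up to $O(1/j)$, $E_0$ consists of quadratic terms with all $2k$ derivatives on the cosines. Products with $a\ne a'$ tend to zero weak-$*$ by nonstationary phase. The terms with $a=a'$ form the trigonometric polynomial $\Theta$ of (4.6), with the same frozen data, evaluated at the phase $jf_a$. They converge weak-$*$ to its mean. By (4.1), $E_0\rightharpoonup-\gamma c_{n,k}b^2$ weak-$*$ in $L^\infty$, and hence strongly in $W^{-k,r}$.

By (4.8) and density, $D_ju\to0$ in $W^{-k,r}$ for every $u\in W^{k,r}$.

**Step 4: convergence in norm.** Let $u_j\rightharpoonup u$ in $W^{k,r}$ and $v_j\rightharpoonup v$ in $W^{k,r'}$. By self-adjointness,
$$\langle D_ju_j,v_j\rangle=\langle D_j(u_j-u),v_j-v\rangle+\langle D_ju,v_j\rangle+\langle u_j-u,D_jv\rangle .$$
The first term tends to zero by (4.8) and Rellich's theorem. The other two tend to zero by Step 3. Every bounded sequence has a weakly convergent subsequence, so $D_j\to0$ in norm. ∎

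## 5. Proof of Theorems A and B

Let $V>0$ be given by Proposition 2.1 for $L=P_g$ and the constant $4K$. Define the smooth function $b>0$ by $\frac{n-2k}2c_{n,k}b^2=V$, and put $g_j=g+bH_j$. By (4.1) and Proposition 4.1, these metrics converge as stated, and $\hat P_{g_j}\to P_g-V$ in norm.

The map $g'\mapsto\hat P_{g'}$ is norm-continuous for the $C^{2k}$ topology. For $k=2$ it is norm-continuous for the $C^2$ topology, by (4.4) and (4.5). In the relevant topology, choose a neighbourhood $\mathcal U_j$ of $g_j$ on which
$$\|g'-g_j\|_{C^0}+\|\hat P_{g'}-\hat P_{g_j}\|<1/j.$$
Lemma 3.2 applies to every sequence $g_j'\in\mathcal U_j$. Hence, for all sufficiently large $j$, every metric in $\mathcal U_j$ satisfies (2). Discard the other indices.

A metric of constant negative $Q$-curvature can be rescaled to have $Q=-1$. So all constants are excluded. ∎

**Remark 5.1.** Let $k=2$ and $n\ge5$, and suppose that $R_g>0$ and $Q_g>0$, as on the round sphere. Every metric that is $C^2$-close to $g$ has $R>0$. By Lemma 3.1 with $\zeta=1$, it is conformal to a metric with $Q>0$. By [HY2], it is then conformal to a metric of constant $Q$-curvature. So Theorem A is false with $C^2$ convergence.

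## 6. Dimensions three and four

In this section $k=2$.

### Theorem C(1) for $n=3$

Here $Q_{u^{-4}g}=-2u^7P_gu$. We begin with an observation that holds for any metric:

$(*)$ *For every nonempty open set $O$ there is a smooth $w>0$ with $Pw>0$ on $M\setminus O$.*

To see this, take a Morse function $f$ and move all its critical points into $O$ by a diffeomorphism, as is usual for Carleman weights. Then $Pe^{\beta f}=(\beta^4|df|^4+O(\beta^3))e^{\beta f}$ is positive off $O$ for large $\beta$.

Consequently, if $u>0$ and $Pu$ is nonzero and does not change sign, then $u\pm\varepsilon w$, for a suitable $O$ and sign, gives a conformal metric with $Q>0$ or $Q<0$. It therefore suffices to find a class containing no metric with $Q>0$, $Q<0$ or $Q\equiv0$.

Let $(M,g)$ be a closed hyperbolic 3-manifold on which $-\Delta$ has an eigenvalue $\lambda\in(0,\frac34)$. Large cyclic covers of a hyperbolic manifold with $b_1>0$ [Mi] have this property. Normalize an eigenfunction by $\max\theta=\max|\theta|=1$. We have
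$$Q_g=\tfrac{15}8,\qquad P_g=\Delta^2-\tfrac12\Delta-\tfrac{15}{16}.$$
So $P_g\theta=-\ell\theta$ with $0<\ell<\frac{15}{16}$. Choose $1<\sigma<\frac{15}{16\ell}$ and put $\zeta=\sigma\theta-1$. Then $P_g\zeta>0$ everywhere, and $\zeta>0$ somewhere.

Take $w$ from $(*)$, with $\overline O\subset\{\zeta>0\}$. Choose a smooth $b$, supported in $\{\zeta>0\}$, so large on $\overline O$ that $(P_g+b^2/8)w>0$ on $M$. For every $s\in[0,1]$ we also have $(P_g+s^2b^2/8)\zeta>0$.

Let $g_{j,s}=g+sbH_j$. If $s_j\to s$, Proposition 4.1 gives $\hat P_{g_{j,s_j}}\to P_g+s^2b^2/8$ in norm. By Lemma 3.1 and the compactness of $[0,1]$, we can fix $j$ so large that the following hold.

- For every $s\in[0,1]$, the range of $P_{g_{j,s}}$ contains a positive function. Its kernel therefore contains none, and $[g_{j,s}]$ has no metric with $Q\equiv0$.
- The class $[g_{j,1}]$ contains a metric with $Q<0$.

Let $I_\pm$ be the set of $s\in[0,1]$ for which $[g_{j,s}]$ contains a metric with $\pm Q>0$. These sets are open, and they are disjoint by self-adjointness. Also $0\in I_+$ and $1\in I_-$. So some $s$ lies in neither set, and $[g_{j,s}]$ is the required class. ∎

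### Theorem C(1) for $n=4$

For $\phi\in\ker P$, the integral $\int Q\phi\,d\mu$ is conformally invariant; this obstruction is studied in [Go]. It suffices to find a metric and a positive $\phi\in\ker P$ with
$$\int Q\,d\mu<0<\int Q\phi\,d\mu.\tag{6.1}$$

Let $(S_1,\gamma_1)$ be a hyperbolic surface of genus two with a very short separating geodesic, so that its first positive eigenvalue satisfies $\lambda_1<\frac14$. This eigenvalue is simple, since $\lambda_2>\frac14$ in genus two [OR]. Let $(S_2,\gamma_2)$ be the Bolza surface, whose first positive eigenvalue exceeds $2$ [Je].

On $S_1\times S_2$, consider $g^s=\gamma_1\oplus s^{-1}\gamma_2$ for $\frac12<s<1$. Its $Q$-curvature is $(4s-1-s^2)/3>0$. The eigenvalues of its Paneitz operator are
$$\lambda\Big(\lambda-\frac{4s-2}3\Big)+\lambda'\Big(2\lambda+\lambda'-\frac{4-2s}3\Big),$$
where $\lambda$ and $\lambda'$ run over the Laplace spectra of the two factors. If $\lambda'\ne0$, then $\lambda'>2s>\frac{4-2s}3$.

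Let $s_0=(3\lambda_1+2)/4$ and $g=g^{s_0}$. Then $P_g\ge0$ and $\ker P_g=\operatorname{span}\{1,\theta\}$, where $\theta$ is a first eigenfunction of $S_1$, normalized in $L^2(d\mu_g)$. Define
$$\nu(g')=\min\Big\{\langle\hat P_{g'}u,u\rangle:\ \int u\,d\mu_g=0,\ \int u^2d\mu_g=1\Big\}.$$
Then $\nu(g^s)$ changes sign at $s_0$.

Choose a constant $a$ and a smooth function $b$ such that $\theta+a>0$ and
$$\int\Big(Q_g-\frac{b^2}{16}\Big)d\mu_g<0<\int\Big(Q_g-\frac{b^2}{16}\Big)(\theta+a)\,d\mu_g.\tag{6.2}$$
To do so, make $\min(\theta+a)$ small, and let $b^2/16$ have integral $2\int Q_g$ and be concentrated near a minimum point of $\theta$.

Construct $H_j$ for the metric $g$. For fixed $s$, the metrics $g^s+bH_j$ converge to $g^s$ in $C^1$, and their curvatures converge weak-$*$. The last term of (4.5) is absent when $n=4$. So the compactness argument after (4.5) shows that their operators converge in norm to $\hat P_{g^s}$. By Gårding's inequality, $\nu(g^s+bH_j)\to\nu(g^s)$.

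The intermediate value theorem now gives $s_j\to s_0$ such that $g_j=g^{s_j}+bH_j$ has $\nu(g_j)=0$. Since $P_{g_j}1=0$, a minimizer $\theta_j$ lies in $\ker P_{g_j}$.

Proposition 4.1 applies to $g_j$. With $\beta$ as in Lemma 3.1, we have $\theta_j=\beta(\hat P_{g_j}+\beta)^{-1}\theta_j$. Hence
$$\|\theta_j\|_{W^{2,p}}\le C\|\theta_j\|_{L^p}\le\tfrac12\|\theta_j\|_{W^{2,p}}+C\|\theta_j\|_{L^2}.$$
After passing to a subsequence and changing signs, $\theta_j\to\theta$ uniformly and weakly in $H^2$. For large $j$, the function $\phi=\theta_j+a$ is positive, and (4.2) and (6.2) give (6.1) for $g_j$. ∎

### Theorem C(2)

Let $\kappa=\int Q\,d\mu$. If $\kappa\ge0$, Gursky [G] proved that $P\ge0$, that $\ker P=\mathbb R$, and that $\kappa<16\pi^2$ unless the class is that of the round sphere. Existence then follows from Chang and Yang [CY]. So assume $\kappa<0$, with no hypothesis on $\ker P$.

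**Step 1: a metric with $Q<0$.** Let $G_x$ be the Green's function of the conformal Laplacian with pole $x$. Hang and Yang [HY1, Proposition 5.1] proved that
$$P\log G_x=16\pi^2\delta_x-\tfrac12|\mathrm{Ric}_{G_x^2g}|_g^2-Q.\tag{6.3}$$
Testing with $1$ shows that $\mathrm{Ric}_{G_x^2g}\not\equiv0$.

Let $0\le\phi\in\ker P$ be nonzero. If $\phi(x)=0$ for some $x$, testing (6.3) with $\phi$ gives
$$\int Q\phi=-\tfrac12\int|\mathrm{Ric}_{G_x^2g}|_g^2\,\phi<0,$$
because $\{\phi>0\}$ is dense by unique continuation, as in [HY1]. Subtracting $\min\phi$ and using $\kappa<0$, we obtain $\int Q\phi<0$ in all cases.

The functionals $\phi\mapsto\int f\phi$, with $f>0$ smooth, form an open convex cone in $(\ker P)^*$. This cone contains $\phi\mapsto-\int Q\phi$, since otherwise a separating hyperplane would give a nonzero $\phi\ge0$ in $\ker P$ with $\int Q\phi\ge0$. By the Fredholm alternative, $Pw+Q=-f$ is solvable for some $f>0$. We may therefore assume that $Q<0$ and that the volume is $1$.

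**Step 2: a saddle point.** On $X=\{w\in H^2:\int w=0\}$, define
$$I(w)=\tfrac12\langle Pw,w\rangle+\Phi(w),\qquad\Phi(w)=\int Qw+\frac{|\kappa|}4\log\int e^{4w}.$$
The functional $\Phi$ is convex, and $\Phi(0)=0$. By the Moser–Trudinger inequality, it is $C^1$ with compact derivative.

Fix $0<\varepsilon<\frac12\min|Q|$, and apply Jensen's inequality with the bounded probability density $|\kappa|^{-1}\big(-Q+\varepsilon(\operatorname{sgn}w-\int\operatorname{sgn}w)\big)$. This gives the first of the bounds
$$\varepsilon\|w\|_{L^1}-C\le\Phi(w)\le C\|w\|_{L^\infty};$$
the second is immediate.

Split $X=X_-\oplus X_0\oplus X_+$ according to the sign of the eigenvalues of $P$. The first two spaces are finite dimensional. The functional $I$ is bounded below on $X_0\oplus X_+$, and tends to $-\infty$ at infinity in $X_-$.

Suppose that $I'(w_i)\to0$. Testing with eigenfunctions in $X_-$ shows that the components $w_i^-$ are bounded. Convexity gives $\Phi'(w)w\ge\Phi(w)$, so
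$$o(\|w_i\|_{H^2})=I'(w_i)w_i\ge c\|w_i^+\|_{H^2}^2+\varepsilon\|w_i\|_{L^1}-C .$$
Since $\|w_i^0\|_{H^2}\le C\|w_i\|_{L^1}$, the sequence is bounded. It has a convergent subsequence because $\Phi'$ is compact and $P$ is Fredholm. So $I$ satisfies the Palais–Smale condition.

Rabinowitz's saddle point theorem [R], or minimization if $X_-=0$, gives a critical point. It solves
$$Pw+Q=\kappa\,\frac{e^{4w}}{\int e^{4w}}.$$
It is smooth by elliptic regularity, and $e^{2w}g$ has constant $Q$-curvature. ∎

## References

[B] G. A. Burnett, The high-frequency limit in general relativity, *J. Math. Phys.* 30 (1989).

[CM] D. Cioranescu, F. Murat, A strange term coming from nowhere, in *Topics in the Mathematical Modelling of Composite Materials*, Birkhäuser, 1997.

[CY] S.-Y. A. Chang, P. C. Yang, Extremal metrics of zeta function determinants on 4-manifolds, *Ann. of Math.* 142 (1995).

[DM] Z. Djadli, A. Malchiodi, Existence of conformal metrics with constant Q-curvature, *Ann. of Math.* 168 (2008).

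[FG] C. Fefferman, C. R. Graham, *The Ambient Metric*, Ann. of Math. Studies 178, 2012.

[G] M. J. Gursky, The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE, *Comm. Math. Phys.* 207 (1999).

[GHL] M. J. Gursky, F. Hang, Y.-J. Lin, Riemannian manifolds with positive Yamabe invariant and Paneitz operator, *IMRN* (2016).

[GJMS] C. R. Graham, R. Jenne, L. J. Mason, G. A. J. Sparling, Conformally invariant powers of the Laplacian I: Existence, *J. London Math. Soc.* 46 (1992).

[GM] M. J. Gursky, A. Malchiodi, A strong maximum principle for the Paneitz operator and a non-local flow for the Q-curvature, *J. Eur. Math. Soc.* 17 (2015).

[Go] A. R. Gover, Q curvature prescription; forbidden functions and the GJMS null space, *Proc. Amer. Math. Soc.* 138 (2010).

[GZ] C. R. Graham, M. Zworski, Scattering matrix in conformal geometry, *Invent. Math.* 152 (2003).

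[H] F. Hang, A remark on the fourth order Q curvature on manifolds with dimension at least 5, arXiv:2608.30073.

[HY1] F. Hang, P. C. Yang, Sign of Green's function of Paneitz operators and the Q curvature, *IMRN* (2015).

[HY2] F. Hang, P. C. Yang, Q-curvature on a class of manifolds with dimension at least 5, *Comm. Pure Appl. Math.* 69 (2016).

[HY3] F. Hang, P. C. Yang, Lectures on the fourth order Q curvature equation, arXiv:1509.03003.

[Je] F. Jenni, Über den ersten Eigenwert des Laplace-Operators auf ausgewählten Beispielen kompakter Riemannscher Flächen, *Comment. Math. Helv.* 59 (1984).

[Li] M. Li, On the positivity of Yamabe invariant and Paneitz operator, arXiv:2608.09279.

[Mi] J. J. Millson, On the first Betti number of a constant negatively curved manifold, *Ann. of Math.* 104 (1976).

[MN] S. Mazumdar, C. B. Ndiaye, Barycenter technique for the higher order Q-curvature equation, arXiv:2603.06249.

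[MV] S. Mazumdar, J. Vétois, Existence results for the higher-order Q-curvature equation, *Calc. Var. Partial Differential Equations* 63 (2024).

[OR] J.-P. Otal, E. Rosas, Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$, *Duke Math. J.* 150 (2009).

[R] P. H. Rabinowitz, *Minimax Methods in Critical Point Theory with Applications to Differential Equations*, CBMS 65, AMS, 1986.
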